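\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[OPUC with Sturmian Verblunsky Coefficients]{Orthogonal Polynomials on the Unit Circle with Sturmian Verblunsky Coefficients:\\ The Spectral Type of the Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{orthogonal polynomials, Fibonacci sequence, trace map, canonical systems}

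\begin{abstract}
We determine the spectral type of every measure on the unit circle whose Verblunsky coefficients form a Sturmian sequence, and of all its Aleksandrov measures. For each frequency and alphabet, at most four of these measures are purely singular continuous. All others, including the Fibonacci measure, are sums of isolated point masses and give weight zero to their essential support. Half-line Sturmian Schr\"odinger operators obey the same dichotomy, with exactly six singular continuous cases.
\end{abstract}

\maketitle

\section{Introduction}

Probability measures with infinite support on the unit circle $\partial\D$ are parametrized by sequences in the open unit disk $\D$. The orthonormal polynomials of such a measure $\mu$ satisfy the Szeg\H{o} recursion
\begin{equation}\label{e.szego}
\begin{pmatrix}\varphi_{n+1}(w)\\ \varphi_{n+1}^*(w)\end{pmatrix}
=(1-|\alpha_n|^2)^{-1/2}\begin{pmatrix} w&-\bar\alpha_n\\ -\alpha_n w&1\end{pmatrix}
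\begin{pmatrix}\varphi_{n}(w)\\ \varphi_{n}^*(w)\end{pmatrix},
\end{equation}
and the numbers $\alpha_n\in\D$ are called its Verblunsky coefficients. They define the CMV matrix with spectral measure $\mu$. They are also the Schur parameters of $\mu$: there are analytic functions $f_n:\D\to\D$ with
\begin{equation}\label{e.schur}
\int\frac{e^{it}+w}{e^{it}-w}\,d\mu(e^{it})=\frac{1+wf_0(w)}{1-wf_0(w)},\qquad
f_n=\frac{\alpha_n+wf_{n+1}}{1+\bar\alpha_nwf_{n+1}}.
\end{equation}
We refer to \cite{S} for this material.

Here the coefficients are given, and we ask for the Lebesgue decomposition of $\mu$. Let $\nu\in(0,1)$ be irrational. The Sturmian words of frequency $\nu$ and phase $\theta\in\R/\Z$ are
$$
\omega_j=\chi_{[1-\nu,1)}(\theta+j\nu \bmod 1)\quad\text{and}\quad \omega_j=\chi_{(1-\nu,1]}(\theta+j\nu\bmod 1),\qquad j\in\Z .
$$
As $\theta$ varies they form a subshift $\Omega_\nu$. Choose distinct $\alpha,\beta\in\D$, and for $n\ge0$ set $\alpha_n=\alpha$ if $\omega_{n+1}=0$ and $\alpha_n=\beta$ if $\omega_{n+1}=1$. For $\lambda\in\partial\D$, the Aleksandrov measure $\mu_{\omega,\lambda}$ is the measure with coefficients $\lambda\alpha_n$. The choice $\nu=(3-\sqrt5)/2$, $\theta=0$ gives the Fibonacci sequence $\alpha\beta\alpha\alpha\beta\ldots$.

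The support of $\mu_{\omega,\lambda}$ consists of the essential support, which does not depend on $\omega$ or $\lambda$, and of isolated points in its gaps. In the Fibonacci case, Simon \cite[Section~12.8]{S2} showed that the essential support is a Cantor set of zero Lebesgue measure, and that $\mu_{\omega,\lambda}$ is pure point for almost every $\lambda$. Damanik, Munger and Yessen \cite{DMY} studied the fractal dimensions of this set and proved that it contains no point mass, for any $\omega$ and $\lambda$. Each $\mu_{\omega,\lambda}$ is thus the sum of a discrete measure in the gaps and a singular continuous measure on the Cantor set. These results do not say whether the second summand is present for a given $\lambda$, for instance for the Fibonacci measure itself.

The same question arises for Schr\"odinger operators. On the whole line, Sturmian potentials always give purely singular continuous spectrum \cite{Su,BIST,DL,DKL}. On the half-line, edge states appear in the gaps (see \cite{KP}), and the question is whether they are complete.

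We answer both questions for all values of the parameters. \emph{The measure $\mu_{\omega,\lambda}$ gives weight zero to its essential support, unless $(\omega,\lambda)$ is one of at most four explicit reflection symmetric pairs, for which it is purely singular continuous} (Theorem~\ref{t.opuc}). In particular, the Fibonacci measure and all its Aleksandrov measures are discrete. \emph{Among the half-line Sturmian Schr\"odinger operators with a given frequency and coupling, exactly six are purely singular continuous, and for all others the edge states form a basis} (Theorem~\ref{t.schr}). No arithmetic condition on $\nu$ is needed. For comparison, Sabot \cite{Sab} found a similar dichotomy for a self-similar string with Dirichlet or Neumann boundary condition. Avila and Damanik \cite{AD} showed that the essential spectrum has weight zero for Baire generic bounded potentials.

The proof compares the right and left half-lines. If the Cantor set has positive weight, the relative Fatou theorem makes the imaginary parts of the two Weyl functions asymptotically proportional near typical points of it. By de Branges' uniqueness theorem, all rescaling limits at these points are then reflection symmetric canonical systems. The trace map invariant allows us to carry this symmetry back to the word $\omega$. Rescaling Weyl functions and applying de Branges' theorem is a method we take from work of Eichinger, Luki\'c, Simanek and Woracek on universality limits \cite{ELS,ELW}.

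\section{Trace Map, Invariant, and Tangent Systems}

This section treats both models at once. The terminology, and the standard facts (C1)--(C4) and (S1)--(S3), are collected in Appendix~\ref{a}. In brief, a \emph{block} is the transfer matrix of a canonical system on a bounded interval, multiplied by a constant in $\SL$. It is \emph{definite} if its Gram matrix is positive definite. Matrices act by M\"obius transformations, written $g\cdot\tau$.

\subsection{Preliminary Results on Sturmian Systems}

For $C,D\in\mathrm{SL}(2,\C)$, put $x=\tr C$, $y=\tr D$, $p=\tr CD$ and $Q=CD-DC$. Then $\tr Q=0$, $QC=C^{-1}Q$, $QD=D^{-1}Q$, and
\begin{equation}\label{e.fricke}
\begin{aligned}
4I:=-\det Q&=\tr (CDC^{-1}D^{-1})-2=x^2+y^2+p^2-xyp-4\\
&=(p-xy/2)^2-(x^2-4)(y^2-4)/4 .
\end{aligned}
\end{equation}
The invariant $I$ does not change if one member of the pair is replaced by the product.

Now fix two blocks $X_0(z),X_1(z)$, and let $Q(z),I(z)$ refer to this pair. For a finite word $u=u_1\cdots u_l$, write $T_u=X_{u_1}\cdots X_{u_l}$. Put $A_n=T_{v_n}$, where $v_n$ is the standard word of length $q_n$ from (S1). Every pair $(A_n,A_{n-1})$ has invariant $I$.

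\begin{definition}
We call $(X_0,X_1,\nu)$ a Sturmian system if $I\not\equiv0$ and $T_u$ is definite for some factor $u$ of $\Omega_\nu$. We put
$$
\Sigma=\{E\in\R:\ \sup\nolimits_n|\tr A_n(E)|<\infty,\ I(E)\ge0\},\qquad \Sigma_+=\{E\in\Sigma: I(E)>0\}.
$$
We speak of a limit system if $I$ is a positive constant and $0\in\Sigma$.
\end{definition}

For a one-sided word $\xi$, let $m(\xi)=\lim_jT_{\xi_1\cdots\xi_j}\cdot i$ be its Weyl function. Given $\omega\in\Omega_\nu$, write $\omega^+=\omega_1\omega_2\cdots$ and $\omega^-=\omega_0\omega_{-1}\cdots$, and set
$$
m_+=m(\omega^+),\qquad m_-=\lim_{j\to\infty}T_{\omega_{-j}\cdots\omega_0}^{-1}\cdot(-i).
$$
These functions map $\C_+$ to $\C_+$ and $\C_-$, respectively. Let $\mu$ be the measure in the Herglotz representation of $m_+$. Near a real point with $I>0$, the matrix $Q$ sends $-i$ into $\C_+$. Since $Q$ conjugates $X_0,X_1$ to their inverses, we have there
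\begin{equation}\label{e.Q}
m_-=Q\cdot m(\omega^-),\qquad m(\omega^-)=Q\cdot m_- .
\end{equation}
With $\sigma=\diag(1,-1)$, the blocks $\sigma X_0^{-1}\sigma,\sigma X_1^{-1}\sigma$ define the \emph{mirror system}. It has the same $I$ and $\Sigma$, and its Weyl function for the word $\omega^-$ is $-m_-$. So statements about $m_+$ have counterparts for $m_-$.

The first lemma adapts the escape argument of \cite{Su,BIST}.

\begin{lemma}\label{l.gap}
If $E\in\R\setminus\Sigma$, then $m_\pm$ are meromorphic near $E$, real on the real axis there, and $m_+(E)\ne m_-(E)$.
\end{lemma}

\begin{proof}
We claim that $|\tr A_n|>2$ on a fixed real neighborhood of $E$ for all large $n$. This holds wherever $I<0$. Indeed, \eqref{e.fricke} excludes the traces $\pm2$. An elliptic $A_n$ is excluded because, if $C$ is a rotation, then $CD-DC$ is symmetric and traceless, and so has determinant $\le0$.

Suppose next that $\tr A_n(E)$ is unbounded. Run in order through the unordered pairs $\{A_n,A_n^jA_{n-1}\}$, $n\ge1$, $0\le j<a_{n+1}$. At each step, one member of the current pair $\{C,D\}$ is replaced by the product. The product has trace $xy-x^-$, where $x^-=\tr C^{-1}D$. After the first step, $x^-$ is the trace of the matrix last discarded.

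Call the pair escaping if $|x|,|y|>2$ and $|x^-|<|xy|/2$. This is an open condition. It passes to the next pair, because $|xy-x^-|>|xy|/2>\max(|x|,|y|)$. So it suffices to find an escaping pair at $E$. Let $K\ge2$ bound the initial values of $|x|,|y|,|x^-|$. The first pair with $|x|,|y|>K$ has $|x^-|\le K$ and is escaping. If there were no such pair, then $|\tr A_n|>K$ would force $|\tr A_{n-1}|,|\tr A_nA_{n-1}|\le K$, and \eqref{e.fricke} would bound $\tr A_n(E)$. This proves the claim.

The word $\omega$ is a limit of shifts of the periodic words with periods $v_n$. For a periodic word with period matrix $C$, one has $1/(m_+-m_-)=\pm C_{21}/\sqrt{(\tr C)^2-4}$, which is analytic and real on our neighborhood. In the limit, the Herglotz function $-1/(m_+-m_-)$ has no mass there. Hence $m_+-m_-$ is meromorphic and real there, and so are its Herglotz summands $m_+$ and $-m_-$. The same argument applies to $g\cdot m_\pm$ for any $g\in\SL$. Choosing $g$ so that $g\cdot m_\pm(E)$ are finite gives the last assertion.
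\end{proof}

\begin{lemma}\label{l.frame}
If $C,D\in\SL$ satisfy $|\tr C|,|\tr D|\le K$ and $0<I\le K$, then there is $h\in\SL$ such that the norms of $h^{-1}Ch$ and $h^{-1}Dh$ are bounded in terms of $K$.
\end{lemma}

\begin{proof}
Conjugate $Q$ to diagonal form. Then $QC=C^{-1}Q$ gives $C_{11}=C_{22}$, and likewise $D_{11}=D_{22}$. So the diagonal entries are bounded, and so are $C_{12}C_{21}$ and $D_{12}D_{21}$. The numbers $C_{12}D_{21}$ and $D_{12}C_{21}$ have bounded product and difference $\pm2\sqrt I$, so they are bounded too. Thus $\max(|C_{12}|,|D_{12}|)\max(|C_{21}|,|D_{21}|)$ is bounded. Both factors are nonzero, and a diagonal conjugation makes them equal.
\end{proof}

\subsection{Tangent Systems}

Fix a compact set $F\subset\Sigma_+$ on which the traces $\tr A_n$ are bounded uniformly in $n$. The set $\Sigma_+$ is a countable union of such sets. From now on we pass to subsequences without comment.

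\begin{definition}
Let $E_k\in F$ and $\eps_k>0$, and let $g_k\in\SL$ be upper triangular. The triple $(E_k,\eps_k,g_k)$ is a zoom if $\eps_k\to0$ and the functions
$$
M^k_\pm(\zeta)=g_k^{-1}\cdot m_\pm(E_k+\eps_k\zeta)
$$
converge on $\C_+$ to functions $M_\pm$ with values in $\C_\pm$. We denote the curves of $M_\pm$ by $\Gamma_\pm$.
\end{definition}

By (C2), the curves of $M_\pm^k$ arise from the curves of $\omega$ at energy $E_k$ through $\Gamma\mapsto\eps_kg_k^{-1}\Gamma g_k^{-T}$. We call them the rescaled curves. The increment of a rescaled curve along a factor of $\omega$ is the \emph{rescaled Gram matrix} of that factor.

Let $n=n_k\to\infty$ be a sequence of levels, and consider the $n$-partition of $\omega$ into tiles. Let $u$ be the part of the tile containing site $1$ that lies to the left of this site. Put $h_k=T_u(E_k)g_k$. We say that the triple is \emph{adapted to level $n$} if
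\begin{itemize}
\item the matrices $h_k^{-1}A_n(E_k)h_k$ and $h_k^{-1}A_{n-1}(E_k)h_k$ are bounded, and
\item $\eps_k\tr\big(h_k^{-1}G_{A_n}(E_k)h_k^{-T}\big)$ stays in a compact subset of $(0,\infty)$.
\end{itemize}
Adapted triples exist for any $E_k\in F$ and any levels. Take $h_k$ from Lemma~\ref{l.frame} and multiply it on the right by a rotation to make $g_k$ triangular.

For an adapted triple, $\eps_k\to0$. Indeed, $\sqrt{\det}$ is superadditive and the number of disjoint copies of a definite factor in $v_n$ tends to infinity, so $\det G_{A_n}\to\infty$ uniformly on $F$. Since $v_{n-1}$ is a prefix of $v_n$, (C4) provides limit blocks
$$
A(\zeta)=\lim h_k^{-1}A_n(E_k+\eps_k\zeta)h_k,\qquad B(\zeta)=\lim h_k^{-1}A_{n-1}(E_k+\eps_k\zeta)h_k .
$$
The block $A$ is nonconstant, and the curve of $B$ is an initial part of the curve of $A$. The invariant of $(A,B)$ is a positive constant. The sequences of tiles around site $1$ converge to a two-sided word $s$ in $A$ and $B$.

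We single out two kinds of level sequences:
\begin{itemize}
\item \emph{Type I}: for each $j\ge1$, the partial quotient $a_{n+j}$ is eventually independent of $k$. Then $s$ is Sturmian with an irrational frequency $\nu'$.
\item \emph{Type II}: $a_{n+1}\to\infty$. Then $s$ contains at most one $B$.
\end{itemize}
Every $\nu$ admits levels of at least one type. In both types, $AA$ occurs in $s$ infinitely often in both directions.

\begin{lemma}\label{l.tangent}
For an adapted triple, $\tr A$ is nonconstant and $A^2$ is definite. If the levels are of type I or II, then the triple is a zoom and $M_+=P\cdot m(s^+)$ for some block $P$. Moreover, $M_+$ is neither a constant nor a M\"obius function of $\zeta$. In type I, $(A,B,\nu')$ is a limit system.
\end{lemma}

\begin{proof}
Let $H=(h_{ij})$ be the Hamiltonian of $A$ and $G\ne0$ its integral. Then
$$
A(\zeta)A(0)^{-1}=\one-\zeta GJ+\zeta^2\iint_{t<t'}H(t)JH(t')J+\cdots .
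$$
Suppose that $\tr A$ is constant, so that $\tr(GJA(0))=0$. This is impossible if $A(0)$ is elliptic, and $A(0)\neq\pm\one$ because $I>0$. If $A(0)$ is parabolic and upper triangular, we get $G_{22}=0$. If $A(0)=\diag(\kappa,\kappa^{-1})$, we get $G_{12}=0$, and the coefficient of $\zeta^2$ in $\tr A$ becomes
$$
-\iint_{t<t'}\big(\kappa h_{11}(t)h_{22}(t')+\kappa^{-1}h_{22}(t)h_{11}(t')\big).
$$
Its vanishing gives $G_{11}G_{22}=0$. In either case the range of $G$ is an eigenline of $A(0)$. After a conjugation and a scaling of $\zeta$,
$$
A(\zeta)=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix}\begin{pmatrix}\kappa&*\\0&\kappa^{-1}\end{pmatrix},\qquad
B(\zeta)=\begin{pmatrix}1&b\zeta\\0&1\end{pmatrix}B(0),\qquad 0\le b\le1 .
$$
Here $B(0)_{21}\ne0$, since $I>0$. The coefficient of $\zeta^2$ in \eqref{e.fricke} is $B(0)_{21}^2\,(b+(1-b)\kappa^{-2})>0$. This contradicts the constancy of the invariant, so $\tr A$ is nonconstant. If $A^2$ were not definite, the range of $G$ would again be an eigenline of $A(0)$, and $\tr A$ would be constant.

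In types I and II, the rescaled curves converge tile by tile to the curves of $s$, cut at a point of the central tile. The limits contain infinitely many definite pieces. By (C1) and (C3) we have a zoom, and the formula for $M_+$ follows. As $\Gamma_+$ does not end in a ray of rank one, $M_+$ is not a M\"obius function of $\zeta$.

If $M_+$ were constant, $\Gamma_+$ would be a ray with positive definite direction. Along $AA$ this means that, after a conjugation, the Hamiltonian of $A$ is scalar and $A(0)$ is a rotation. Then $A(\zeta)=\pm\one$ for some real $\zeta$, contradicting $I>0$.

In type I, the traces of the standard words in $A(0),B(0)$ are limits of the traces $\tr A_{n+j}(E_k)$. They are therefore bounded.
\end{proof}

\begin{lemma}\label{l.point}
{\rm(a)} If $E\in\Sigma_+$, then $m_+$ has no nonreal nontangential limit at $E$ and is not meromorphic near $E$, and $\mu(\{E\})=0$. In particular, $\mu$ is singular continuous on $\Sigma_+$.

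{\rm(b)} Every adapted triple satisfies $\eps_k\|g_k\|^2\to0$.

{\rm(c)} Consider a limit system and an entire function $Z:\C\to\mathrm{SL}(2,\C)$ that is real on $\R$. If $Z\cdot m_+=m_+$ or $Z\cdot m_-=m_-$, then $Z=\pm\one$.
\end{lemma}

\begin{proof}
(a) In each excluded situation, suitable real M\"obius images of $m_+(E+\eps\zeta)$ tend to $i$ or to $\zeta$ as $\eps\to0$. Take an adapted zoom with $E_k=E$. By (C4), its limit $M_+$ is a real M\"obius image of $i$ or $\zeta$. This contradicts Lemma~\ref{l.tangent}.

(b) Let $G_L(E)$ be the Gram matrix of $\omega_1\cdots\omega_L$, and take an adapted zoom with $E_k=E\in F$. There are $L_k\to\infty$ such that the first $L_k$ letters have bounded rescaled Gram matrix and are followed by two tiles $v_n$. The rescaled Gram matrix of these two tiles is bounded below. So $G_{L_k+2q_n}(E)\ge(1+c)G_{L_k}(E)$ for some $c>0$. Hence the least eigenvalue of $G_L(E)$ tends to infinity with $L$. By Dini's theorem this is uniform on $F$.

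For any adapted triple and any fixed $L$, the first $L$ letters lie in two tiles when $k$ is large. Therefore $\eps_kg_k^{-1}G_L(E_k)g_k^{-T}\le C\one$, with $C$ independent of $L$. This gives (b).

(c) By mirror symmetry it suffices to treat $m_+$. If $Z\ne\pm\one$, then $m_+$ solves a nontrivial equation of degree at most two with real entire coefficients. If the equation is linear, or its discriminant is nonnegative near $0$, then $m_+$ is meromorphic near $0$. Otherwise $m_+$ has nonreal limits on an interval, which lies in $\Sigma_+$ by Lemma~\ref{l.gap}. Both cases contradict (a).
\end{proof}

Near $F$ we shall divide $Q$ by $2\sqrt I$, so that $\det Q=-1$ and $Q^2=\one$. By part (b), an adapted triple then satisfies, locally uniformly in $\zeta$,
\begin{equation}\label{e.Qconst}
g_k^{-1}Q(E_k+\eps_k\zeta)Q(E_k)g_k\to\one,\qquad g_k^{-1}Q(E_k)Q(E_k+\eps_k\zeta)g_k\to\one .
\end{equation}

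An adapted zoom of type II is called \emph{elliptic} if $|\tr A(0)|<2$.

\begin{lemma}\label{l.elliptic}
Let $(E_k,\eps_k,g_k)$ be adapted to level $n$, and write $a=a_{n+1}$.

{\rm(a)} If $a$ is bounded, the triple is also adapted to level $n+1$.

{\rm(b)} If $a\to\infty$, the set of real $\zeta_0$ with $|\tr A(\zeta_0)|<2$ is nonempty, and $M_+$ has nonreal boundary values on it. If $\zeta_0$ belongs to this set, $E_k'\in F$ and $(E_k'-E_k)/\eps_k\to\zeta_0$, then $(E_k',\eps_k,g_k)$ is an elliptic zoom.

{\rm(c)} Suppose the zoom is elliptic, $b_k\to\infty$ and $b_k\le a$. Then $(E_k,\eps_k/b_k,g_k)$ is a zoom. Parametrize its curves by the number of tiles divided by $b_k$. Then $\Gamma_\pm$ are polygonal lines whose velocities are positive definite and all have the same determinant. Their corners are exactly the nonzero limit positions of the defects. For $b_k=a$, this zoom is adapted to level $n+1$.
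\end{lemma}

\begin{proof}
(a) The matrix $A_{n+1}=A_n^aA_{n-1}$, and the change of $h_k$ from one level to the next, involve only a bounded number of bounded factors.

(b) By Picard's theorem, $\tr A$ takes a value in $(-2,2)$. This can happen only at a real point, since for nonreal $\zeta$ the map $A(\zeta)^2$ strictly contracts a half-plane, by (C3). The function $M_+$ is the image under a block of a fixed point of $A(\zeta)$, and the fixed points at $\zeta_0$ are nonreal. Passing to $E_k'$ changes $h_k$ by a bounded factor on the right. The new limit pair is conjugate to $(A(\zeta_0+\cdot),B(\zeta_0+\cdot))$.

(c) After a bounded change of $h_k$, the matrix $h_k^{-1}A_n(E_k)h_k$ is a rotation through an angle that stays away from $\pi\Z$. In this basis, $\eps_k$ times the Gram matrix of $j$ consecutive tiles $v_n$ equals $jc_k\one+O(1)$, where $c_k\to c>0$. A defect contributes $O(1)$, and only boundedly many defects lie in a bounded parameter range. Across a defect the velocity changes from $c\,gg^T$ to $c\,gB(0)B(0)^Tg^T$ for some $g\in\SL$. These two matrices are not proportional, because $B(0)$ does not commute with $A(0)$ and hence is not a rotation. The last assertion follows from the same estimate and the boundedness of rotations.
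\end{proof}

The next lemma says that a limit system determines its word.

\begin{lemma}\label{l.rigid}
Consider a limit system with frequency $\nu'$, words $s,\tilde s\in\Omega_{\nu'}$, and blocks $P,\tilde P$. If $P\cdot m(s^+)=\tilde P\cdot m(\tilde s^+)$, then some tail of $s^+$ equals some tail of $\tilde s^+$.
\end{lemma}

\begin{proof}
Write $\xi_{>j}=\xi_{j+1}\xi_{j+2}\cdots$. Put $T_j=PT_{s_1\cdots s_j}$ and $\tilde T_j=\tilde PT_{\tilde s_1\cdots\tilde s_j}$. By (C1) the two systems have the same curve. So for every large $j$ there is $j'$ with
$$
T_jY_j=\tilde T_{j'},
$$
where $Y_j$ is a matrix in $\SL$ times a final piece of $X_0$ or $X_1$. We have $Y_j\cdot m(\tilde s_{>j'})=m(s_{>j})$. By (C3), the values at $z=i$ of all the functions $m(\xi)$ lie in a compact subset of $\C_+$. Hence (C4) shows that the $Y_j$ are bounded, locally uniformly in $z$.

We claim that $j'-j$ is bounded. Take $z=i$, and define $\psi$ on one-sided Sturmian words by
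$$
X_{\xi_1}\binom{m(\xi_{>1})}{1}=\kappa(\xi)\binom{m(\xi)}{1},\qquad\psi=\log|\kappa| .
$$
All sufficiently long factors contract the hyperbolic metric uniformly, so the variations of $\psi$ decay exponentially. By (S3),
$$
\sum_{l=0}^{j-1}\psi(\xi_{>l})=Lj+O(1)
$$
uniformly in $\xi$. The same contraction gives $L>0$, since the derivative of $T_{\xi_1\cdots\xi_j}$ at $m(\xi_{>j})$ has modulus $e^{-2Lj+O(1)}$. Applying $T_jY_j=\tilde T_{j'}$ to the vector $(m(\tilde s_{>j'}),1)^T$ gives $Lj=Lj'+O(1)$, as claimed.

Absorbing boundedly many blocks or their inverses into $Y_j$, we may take $j'=j$. Then
\begin{equation}\label{e.cohom}
X_{s_{j+1}}Y_{j+1}=Y_jX_{\tilde s_{j+1}} .
\end{equation}

If the phases of $s$ and $\tilde s$ differ by an element of $\Z+\nu'\Z$, we are done. Suppose they do not. Choose two sequences of forward shifts along which the phase of $s$ tends to $0$, once from the right and once from the left. The shifts of $s$ converge to two words $x,x'$ that differ only by interchanging two distinct letters at the sites $-1$ and $0$. The shifts of $\tilde s$ converge to the same word $y$ in both cases, because the limiting phase is not in $\Z+\nu'\Z$.

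By Montel's theorem there are locally bounded two-sided sequences $Y_j$ and $Y_j'$ that solve \eqref{e.cohom} for $(x,y)$ and $(x',y)$, respectively. Then $Z_j=Y_j(Y_j')^{-1}$ is locally bounded and satisfies
$$
X_{x_{j+1}}Z_{j+1}=Z_jX_{x'_{j+1}} .
$$
For $z\in\C_+$, the vectors $e$ with $T_{x_1\cdots x_j}^{-1}e\to0$ form the line spanned by $(m(x^+),1)^T$. Since $x^+=x'^+$, the matrix $Z_0$ preserves this line. So $Z_0=\pm\one$ by Lemma~\ref{l.point}(c). The same argument on the left gives $Z_{-2}=\pm\one$. Hence $X_0X_1=\pm X_1X_0$, which contradicts $I>0$.
\end{proof}

\subsection{Model-Independent Implications}

\begin{theorem}\label{t.main}
Consider a Sturmian system and a word $\omega$ of phase $\theta$, and suppose that $\mu(\Sigma_+)>0$. Then:
\begin{enumerate}
\item $2\theta\in\Z+\nu\Z$;
\item every entire matrix function $R$ with $\det R\not\equiv0$ and $m_+=R\cdot m_-$ is upper triangular.
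\end{enumerate}
\end{theorem}

For the rest of this section we assume $\mu(\Sigma_+)>0$ and choose $F$ with $\mu(F)>0$. We first show that all zooms over a suitable subset of $F$ are reflection symmetric.

\begin{lemma}\label{l.sym}
There are compact sets $F\supset F_0\supset F_1\supset F_2\supset F_3$ of positive $\mu$-measure with the following properties.
\begin{enumerate}
\item For every zoom with $E_k\in F_0$, there is a real upper triangular matrix $S$ with $\det S=-1$ such that $M_-=S\cdot M_+$. Equivalently, $\Gamma_-=S\Gamma_+S^T$.
\item If a zoom has $E_k\in F_{j+1}$ and $M_+$ has nonreal boundary values near $\zeta_0\in\R$, then there are $E_k'\in F_j$ with $(E_k'-E_k)/\eps_k\to\zeta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the relative Fatou theorem \cite{Do,Wu}, the quotient of two positive harmonic functions has a finite nontangential limit almost everywhere with respect to the measure of the denominator. So $-\im m_-/\im m_+$ has a nontangential limit $c(E)$ at $\mu$-almost every $E$. By Egorov's theorem we can choose $F_0$ so that the convergence is uniform on $F_0$, in every sector.

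The matrices $g_k$ act by affine maps, so they do not change this quotient. Hence $-\im M_-/\im M_+$ is a constant $c=\lim c(E_k)$. This constant is positive and finite because $M_\pm$ are nonreal. Thus $M_-+cM_+$ is a real constant, which is (1). Applying this to an adapted zoom with $E_k=E$ shows that
\begin{equation}\label{e.cpos}
c(E)>0\qquad\text{for all }E\in F_0 .
\end{equation}

By the Besicovitch density theorem and Egorov's theorem, we can choose $F_{j+1}\subset F_j$ so that
$$
\mu((E-r,E+r)\setminus F_j)=o\big(\mu((E-r,E+r))\big)\quad\text{as }r\to0,
$$
uniformly for $E\in F_{j+1}$. The measure of $M_+^k$ is a multiple of $\mu(E_k+\eps_k\,\cdot\,)$, and it converges vaguely to the measure of $M_+$. Its restriction to the complement of $(F_j-E_k)/\eps_k$ therefore tends vaguely to zero. As $\zeta_0$ lies in the support of the limit measure, (2) follows.
\end{proof}

By (2) and Lemma~\ref{l.elliptic}(b), an adapted zoom of type II with energies in $F_{j+1}$ can be replaced by an elliptic zoom with energies in $F_j$ and the same $\eps_k,g_k$. We call this \emph{moving into a band}. By (1), the conclusions of Lemma~\ref{l.sym} also hold for the mirror system.

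The theorem will follow from two propositions. The first produces long approximate symmetries of $\omega$. The second shows that their centers cannot escape to infinity.

\begin{prop}\label{p.exist}
There are $N=N_k\to\infty$ and $i_k,j_k=o(q_N)$ such that $\omega^+_{>i_k}$ and $\omega^-_{>j_k}$ have a common prefix of length at least $\frac54q_N+q_{N-1}$.
\end{prop}

\begin{prop}\label{p.escape}
There are no words $U=U_k$, $W=W_k$ and levels $N=N_k$ such that $\omega^+$ begins with $UW$, $\omega^-$ begins with $W$, and
$$
|U|\to\infty,\qquad |U|=o(q_N),\qquad |W|\ge\tfrac54q_N .
$$
The same holds with $\omega^+$ and $\omega^-$ interchanged.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p.exist}]
Let $\tilde\omega_j=\omega_{1-j}$. Then $\tilde\omega\in\Omega_\nu$ and $\tilde\omega^+=\omega^-$.

\emph{Unbounded partial quotients.} Take levels with $a=a_{n+1}\to\infty$ and an adapted zoom in $F_1$. Move into a band, and apply Lemma~\ref{l.elliptic}(c) with $b_k=a$. The limit positions of the defects form a set $t+\Z$ with $0<t\le1$. So $\Gamma_+$ has its corners at the positive elements of $t+\Z$, and $\Gamma_-$ has its corners at the positive elements of $-t+\Z$. On both curves the parameter is the same multiple of $\int\sqrt{\det\Gamma'}$. Therefore $\Gamma_-=S\Gamma_+S^T$ forces $t\in\{\frac12,1\}$.

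Up to errors $O(q_n)$, the defects are the places where $q_n$-periodicity fails. So the defects of $\tilde\omega$ lie within $O(q_n)$ of the mirror images of the defects of $\omega$. Thus both $\omega$ and $\tilde\omega$ have a defect at position $(t+o(1))q_{n+1}$, and around it both read $v_n^av_{n-1}v_n^a$. Aligning these two defects gives a common factor of $\omega^+$ and $\omega^-$. It has length at least $(\frac32-o(1))q_{n+1}$ and starts at a position $o(q_{n+1})$ in both words. Since $q_n=o(q_{n+1})$, we can take $N=n+1$.

\emph{Bounded partial quotients.} Take levels of type I and $E\in F_0$. Choose adapted zooms $(E,\eps_k,g_k)$ for $\omega$ and $(E,\eps_k,\tilde g_k)$ for $\tilde\omega$, built from the same $h_k$ up to rotations. Their right limits are $M_+=P\cdot m(s^+)$ and $\tilde M_+=\tilde P\cdot m(\tilde s^+)$, for one and the same limit system. By \eqref{e.Q} and \eqref{e.Qconst},
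$$
M_-^k=(\one+o(1))\,g_k^{-1}Q(E)\tilde g_k\cdot\tilde M_+^k .
$$
By (C4), the real matrices $g_k^{-1}Q(E)\tilde g_k$ are bounded. With Lemma~\ref{l.sym}(1), this gives $M_+=g\cdot\tilde M_+$ for some $g\in\SL$.

By Lemma~\ref{l.rigid}, $s^+$ and $\tilde s^+$ have a common tail. So, after boundedly many tiles are removed, the $n$-partitions of $\omega^+$ and $\omega^-$ agree on a number of tiles that tends to infinity. For each fixed $r$ we have $q_{n+r}=O(q_{n-1})$. We may therefore take $N=n+r_k$, with $r_k\to\infty$ sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.escape}]
By mirror symmetry it suffices to prove the first assertion. Suppose that such words exist.

\emph{Step 1: the level.} We find levels $n$ with $q_n=O(|U|)$, and an adapted zoom in $F_2$ in which the rescaled Gram matrix of $U$ stays away from $0$, such that one of the following holds:
\begin{itemize}
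\item the levels are of type I and $|U|=O(q_n)$;
\item the levels are of type II and $|U|=o(q_{n+1})$.
\end{itemize}

Let $l$ be maximal with $3q_l\le|U|$, and take a triple in $F_3$ adapted to level $l$. One of the first three tiles meeting $U$ is a tile $v_l$ contained in $U$. So the rescaled Gram matrix of $U$ stays away from $0$. If $a_{l+1}\to\infty$ and $|U|=o(q_{l+1})$, take $n=l$.

Otherwise $|U|$ is comparable to $q_{l+1}$. If $a_{l+1}$ is bounded, keep the triple. If $a_{l+1}\to\infty$, move into a band and divide $\eps_k$ by $a_{l+1}$. By Lemma~\ref{l.elliptic}, in both cases we have a triple in $F_2$ adapted to level $l+1$, and the rescaled Gram matrix of $U$ stays away from $0$. If $a_{l+r+1}$ is bounded for every $r\ge1$, take $n=l+1$, which is of type I. If not, take $n=l+r$ for the least $r\ge 1$ with $a_{l+r+1}$ unbounded. By Lemma~\ref{l.elliptic}(a), the triple is still adapted.

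Note that $N\ge n+1$ for large $k$, because $q_n=O(|U|)=o(q_N)$.

\emph{Step 2: the scale of $U$.} In type I, put $\delta_k=\eps_k$. In type II, first move into a band, so that $E_k\in F_1$. The Gram matrix of $U$ still stays away from $0$, since a nonconstant block has nonzero Gram matrix at every energy. Then put $\delta_k=\eps_k$ if $|U|/q_n$ is bounded, and $\delta_k=\eps_k/\lceil|U|/q_n\rceil$ if $|U|/q_n\to\infty$.

Consider the zoom $(E_k,\delta_k,g_k)$, with limits $M_-=S\cdot M_+$. The rescaled Gram matrix of $U$ now has a nonzero finite limit. Since $|W|/|U|\to\infty$, the part of the rescaled right curve that belongs to $UW$ exhausts $\Gamma_+$.

With $z=E_k+\delta_k\zeta$, define
$$
R_k(\zeta)=g_k^{-1}T_U(z)Q(z)g_k .
$$
By \eqref{e.Q}, $R_k\cdot M_-^k$ is the rescaled Weyl function of the word $U\omega^-$. This word agrees with $\omega^+$ along $UW$. By \eqref{e.Qconst}, we can write $R_k=Y_kS_k(\one+o(1))$, where
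$$
Y_k=g_k^{-1}T_U(z)T_U(E_k)^{-1}g_k,\qquad S_k=g_k^{-1}T_U(E_k)Q(E_k)g_k .
$$
The blocks $Y_k$ converge to a nonconstant block. The curve of $Y_k^{-1}R_k\cdot M_-^k$ begins with the rescaled curve of $W$, whose limit contains a definite piece. By (C3), the values of this function at $\zeta=i$ stay in a compact subset of $\C_+$. So $S_k$ is bounded, by (C4).

It follows that $R_k$ converges locally uniformly to a \emph{nonconstant} real entire function $R$ of determinant $-1$, and that
\begin{equation}\label{e.fixed}
M_+=R\cdot M_-=RS\cdot M_+ .
\end{equation}
In type I, we have $M_+=P\cdot m(s^+)$ for a limit system. Lemma~\ref{l.point}(c), applied to $P^{-1}RSP$, gives $RS=\pm\one$. This is a contradiction.

\emph{Step 3: type II.} Here $M_+$ has nonreal boundary values on an interval $\Lambda$ around $0$. If $\delta_k=\eps_k$, this is Lemma~\ref{l.elliptic}(b), and we choose $\Lambda$ so that $|\tr A|<2$ on it. Otherwise $\Gamma_+$ is a polygonal line with at most one corner, so $M_+$ is the image of a nonreal constant under a block.

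Fix $\zeta_0\in\Lambda$. By Lemma~\ref{l.sym}(2), there are $E_k'\in F_0$ with $(E_k'-E_k)/\delta_k\to\zeta_0$. The triple $(E_k',\eps_k,g_k)$ is an elliptic zoom. Pass to the finer zoom $(E_k',\eps_k/a_{n+1},g_k)$. It has limits $M_-'=S'\cdot M_+'$ and a polygonal right curve $\Gamma_+'$.

We have $\eps_k/a_{n+1}=o(\delta_k)$. So in the finer zoom, the matrices $g_k^{-1}T_UQg_k$ converge to the constant $R(\zeta_0)$. Put $g=R(\zeta_0)S'\in\SL$. Then $g\cdot M_+'$ is the limit of the rescaled Weyl functions of $U\omega^-$. By (C1), its curve $g\Gamma_+'g^T$ coincides with $\Gamma'_+$ on the part belonging to $UW$.

As $N\ge n+1$, this part covers the parameter interval $[0,\frac54]$, which has a corner in its interior. So $G\mapsto gGg^T$ fixes two positive definite matrices that are not proportional. In other words, $g$ fixes two points of the hyperbolic plane, and $g=\pm\one$. Thus $R(\zeta_0)$ is upper triangular.

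Since $\zeta_0\in\Lambda$ was arbitrary, $RS$ is upper triangular for all $\zeta$. Now \eqref{e.fixed} is a linear equation for $M_+$ with real entire coefficients, while $M_+$ has nonreal boundary values on $\Lambda$. The equation must be trivial, so $RS=\pm\one$. This again contradicts the fact that $R$ is nonconstant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
(1) Suppose that $2\theta\notin\Z+\nu\Z$. Take $N,i_k,j_k$ from Proposition~\ref{p.exist}, and put $\ell=1+i_k-j_k$. The word $j\mapsto\omega_{\ell-j}$ has phase $-\theta-(\ell+1)\nu$. It agrees with $\omega$ on a window of length at least $\frac54q_N+q_{N-1}$ that starts at site $i_k+1$. By (S2),
$$
0<\Delta:=\|2\theta+(\ell+1)\nu\|<\|q_{N-1}\nu\| ,
$$
where both inequalities are strict by our assumption. In particular, $|\ell|\to\infty$. We treat the case $\ell\to+\infty$. The other case is its mirror image.

By (S2), the two words differ precisely on certain pairs of adjacent sites, and these pairs are spaced at least $q_N$ apart. The set of disagreement is invariant under $j\mapsto\ell-j$. It misses the window and its mirror image, and only $o(q_N)$ sites lie between these two. So at most one pair lies in between, and by symmetry it can only be $\{(\ell-1)/2,(\ell+1)/2\}$.

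Consequently $\omega_j=\omega_{\ell-j}$ from $j=\ell$ to the end of the window. Put $U=\omega_1\cdots\omega_{\ell-1}$. Then $\omega^+$ begins with $UW$ and $\omega^-$ begins with $W$, for a word $W$ with $|W|\ge\frac54q_N$. This contradicts Proposition~\ref{p.escape}.

(2) By Lemma~\ref{l.point}(a), $\mu$ is singular continuous on $F_0$. Hence $\im m_+(E+iy)\to\infty$ as $y\downarrow0$, for uncountably many $E\in F_0$. By \eqref{e.cpos}, also $m_-(E+iy)\to\infty$ at these points. So $R_{21}(E)=0$ at each of them where $\det R(E)\ne0$. Therefore $R_{21}\equiv0$.
\end{proof}

If $2\theta+(\ell+1)\nu\in\Z$, then $\omega$ and $j\mapsto\omega_{\ell-j}$ have the same phase. They either coincide or differ on a single pair of adjacent sites, which must be the central one. This leaves three possibilities, each with some $p\in\Z$:
\begin{itemize}
\item a \emph{site center}: $\omega_{p+j}=\omega_{p-j}$ for all $j$;
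\item a \emph{bond center}: $\omega_{p+j}=\omega_{p+1-j}$ for all $j$;
\item a \emph{flip center}: $\omega_{p+j}=\omega_{p+1-j}$ for $j\ge2$, and $\omega_p\ne\omega_{p+1}$.
\end{itemize}

\section{The Spectral Type of the Measure}

We now return to the unit circle. Call $(\omega,\lambda)\in\Omega_\nu\times\partial\D$ \emph{symmetric} if $\omega_j=\omega_{-j}$ for all $j$, and there are real numbers $\phi,r_0,r_1$ with
\begin{equation}\label{e.symm}
\lambda\alpha=e^{i\phi}r_0,\qquad\lambda\beta=e^{i\phi}r_1,\qquad\cos\phi=-r_{\omega_0} .
\end{equation}
The first condition means $2\theta+\nu\in\Z$, and it is satisfied by two words. So there are four symmetric pairs if $\alpha$ and $\beta$ lie on a line through the origin, and none otherwise.

\begin{theorem}\label{t.opuc}
Let $\nu\in(0,1)$ be irrational, let $\alpha,\beta\in\D$ be distinct, and let $\omega\in\Omega_\nu$ and $\lambda\in\partial\D$.
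\begin{enumerate}
\item If $(\omega,\lambda)$ is not symmetric, then the essential support of $\mu_{\omega,\lambda}$ has weight zero. The measure is a countable sum of point masses, each isolated in its support.
\item If $(\omega,\lambda)$ is symmetric, then $\mu_{\omega,\lambda}$ is purely singular continuous.
\end{enumerate}
\end{theorem}

The Fibonacci sequence has $\theta=0$, so we obtain:

\begin{coro}
For any distinct $\alpha,\beta\in\D$, the measure with Fibonacci Verblunsky coefficients $\alpha\beta\alpha\alpha\beta\ldots$ is pure point, and so is each of its Aleksandrov measures. None of them charges the essential support.
\end{coro}

\begin{proof}[Proof of Theorem~\ref{t.opuc}]
Replacing $\alpha,\beta$ by $\lambda\alpha,\lambda\beta$, we may assume $\lambda=1$. Put $w=e^{iz}$, and use the disk coordinate $\tau=(m-i)/(m+i)$, in which $m=\infty$ corresponds to $\tau=1$. In this coordinate, define
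$$
D=\diag(e^{iz/2},e^{-iz/2}),\qquad \Theta(\alpha)=(1-|\alpha|^2)^{-1/2}\begin{pmatrix}1&\alpha\\ \bar\alpha&1\end{pmatrix},
$$
and $X_0=D\Theta(\alpha)$, $X_1=D\Theta(\beta)$. These are definite blocks, with Hamiltonian $\frac12\one$ on $[0,1]$. By \eqref{e.schur}, $m_+$ corresponds to $\tau=wf_0(w)$. So $\mu$ is a multiple of the periodic lift of $\mu_{\omega,1}$. The invariant is the one computed in \cite{S2,DMY}, and it can be written as
$$
I(z)=\frac{|\alpha-\beta|^2\,\big(\sin^2(z/2)-d^2\big)}{(1-|\alpha|^2)(1-|\beta|^2)},\qquad d=\frac{|\im\bar\alpha\beta|}{|\alpha-\beta|}\in[0,1).
$$
Here $d$ is the distance from $0$ to the line through $\alpha$ and $\beta$. By Lemma~\ref{l.gap}, the essential support of $\mu$ lies in $\Sigma$.

We first show that $\mu$ has no atom at a point $E\in\Sigma$ with $I(E)=0$. At such a point, $X_0(E)$ and $X_1(E)$ are simultaneously triangular over $\C$. By (S3), the diagonal entries of a product along a factor of length $j$ have moduli $e^{\pm cj+O(1)}$. Since $\tr A_n(E)$ is bounded, $c=0$. So for every vector $e\ne0$, the vectors $T_{\omega_1\cdots\omega_j}(E)^{-1}e$ stay away from $0$. The matrix in \eqref{e.szego} is $e^{iE/2}$ times the complex conjugate of $X_{\omega_{n+1}}(E)^{-1}$. Hence $\sum|\varphi_j(e^{iE})|^2=\infty$, and there is no atom \cite[Theorem~2.7.3]{S}. Thus $\mu(\Sigma)=\mu(\Sigma_+)$.

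(1) Suppose that $\mu(\Sigma_+)>0$. By Theorem~\ref{t.main}(1), $\omega$ has a center. Move the origin to $p$, which conjugates all matrices by a transfer matrix. Then \eqref{e.Q} gives $m_+=R\cdot m_-$, where $R$ is conjugate to
$$
X_{\omega_p}^{-1}Q,\qquad Q,\qquad X_{\omega_{p+1}}X_{\omega_p}^{-1}Q
$$
for a site, bond or flip center, respectively. Here $Q=X_0X_1-X_1X_0$ is not normalized. In all three cases $\det R=-4I$, and the traces are $0$, $0$ and $\pm4I$.

By Theorem~\ref{t.main}(2), the eigenvalues of $R$ are entire. So $I$ is the square of an entire function in the first two cases, and $I(I+1)$ is one in the third. If $d>0$, then $I$ has simple zeros. If $d=0$, then $I+1$ has simple zeros. We conclude that $d=0$, and that the center is a site or a bond.

Write $\alpha=e^{i\phi}r_0$ and $\beta=e^{i\phi}r_1$ with real $r_0,r_1$. A rotation turns the blocks into $D\Theta(r_0),D\Theta(r_1)$, and moves the point $\tau=1$ to $e^{-i\phi}$. The involution $\iota(\tau)=-1/\tau$ has fixed points $\pm i$. It conjugates $D$, $\Theta(r_0)$, $\Theta(r_1)$ and their square roots to their inverses.

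The two-sided product $\cdots D\Theta D\Theta\cdots$ is a palindrome. Its center is the middle of a factor $\Theta$ for a site center, and the middle of a factor $D$ for a bond center. Hence $m_+=Y\iota Y^{-1}\cdot m_-$, where $Y$ is the transfer matrix between the origin and this center. By Theorem~\ref{t.main}(2), $Y^{-1}\cdot e^{-i\phi}\in\{\pm i\}$ for all $z$.

If $Y$ involved a factor $D$ or $D^{1/2}$, then $Y$ or $Y^{-1}$ would be a definite block, and this would contradict (C3). So the center is the middle of the factor $\Theta(r)$ at site $0$, where $r=r_{\omega_0}$. Thus $\omega_j=\omega_{-j}$ for all $j$, and
$$
e^{-i\phi}=\Theta(r)^{-1/2}\cdot(\pm i)=-r\pm i\sqrt{1-r^2}.
$$
This is \eqref{e.symm}.

(2) If the pair is symmetric, the same computation gives $m_+=R\cdot m_-$ with a constant invertible $R$ that fixes $m=\infty$. A pole of $m_+$ outside $\Sigma$ would then be a pole of $m_-$, which Lemma~\ref{l.gap} forbids. So $\mu$ is carried by $\Sigma_+$, and Lemma~\ref{l.point}(a) applies.
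\end{proof}

\section{Results for Half-Line Schr\"odinger Operators}

Let $\gamma\in\R\setminus\{0\}$ and $V_j=\gamma\omega_j$. For $t\in\R$, define $H_{\omega,t}$ on $\ell^2(\N)$ by
$$
(H_{\omega,t}u)(j)=u(j+1)+u(j-1)+V_ju(j),\quad j\ge1,\qquad u(0)=tu(1).
$$

\begin{theorem}\label{t.schr}
Let $\nu\in(0,1)$ be irrational, and let $\gamma\ne0$, $\omega\in\Omega_\nu$ and $t\in\R$. Then $H_{\omega,t}$ has purely singular continuous spectrum in the following two cases:
\begin{enumerate}
\item $\omega_j=\omega_{-j}$ for all $j$, and $t=0$;
\item $\omega_j=\omega_{1-j}$ for all $j\ge2$, and $t^2+(V_1-V_0)t=1$.
\end{enumerate}
In every other case, $\ell^2(\N)$ has an orthonormal basis of exponentially decaying eigenvectors of $H_{\omega,t}$, and their eigenvalues lie outside the essential spectrum.
\end{theorem}

Case (1) consists of two operators. In case (2), the phase $\theta=\frac12-\nu$ gives two operators. The two words of phase $-\nu$ give the same two further operators, since for both of them $V_1+t=\gamma/2\pm\sqrt{1+\gamma^2/4}$. So there are exactly six exceptions. The standard half-line Fibonacci Hamiltonian, with $\theta=0$, is pure point for every coupling and every boundary condition.

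\begin{proof}
Use the blocks
$$
X_a=\begin{pmatrix}0&1\\-1&\gamma a-z\end{pmatrix}=\begin{pmatrix}0&1\\-1&\gamma a\end{pmatrix}\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad a=0,1 .
$$
Any product of two of them is definite, and $I=\gamma^2/4$, so $\Sigma=\Sigma_+$. We have $m_\pm=-u_\pm(1)/u_\pm(0)$, where $u_\pm$ are the solutions that decay at $\pm\infty$.

The Borel transform of the spectral measure of $H_{\omega,t}$ and the cyclic vector $\delta_1$ is $m_+/(1+tm_+)$. We therefore conjugate the blocks by the M\"obius map $m\mapsto m/(1+tm)$. Then $\mu$ is this spectral measure, and the point $\infty$ represents the solution $u$ with $u(1)=1$, $u(0)=t$. If $\mu(\Sigma)=0$, then $\mu$ is carried by the discrete spectrum, by Lemma~\ref{l.gap}. The eigenvectors decay exponentially by the Combes--Thomas estimate.

Suppose that $\mu(\Sigma)>0$. By Theorem~\ref{t.main}(1), there is $\ell$ with $\omega_j=\omega_{\ell-j}$ for large $j$. Let $R$ map a solution $\tilde u$ to the solution that equals $\tilde u(\ell-j)$ for large $j$. This map is invertible and polynomial in $z$, and $m_+=R\cdot m_-$. By Theorem~\ref{t.main}(2), for every $z$ there is $\kappa\ne0$ with
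\begin{equation}\label{e.kappa}
u(j)=\kappa\,u(\ell-j)\qquad\text{for large }j .
\end{equation}

Each $u(j)$ is a polynomial in $z$. For $j\ge1$ its degree is $j-1$. If $t\ne0$, its degree is $-j$ for $j\le0$. If $t=0$, then $u(0)=0$, $u(-1)=-1$, and the degree is $-j-1$ for $j\le-1$.

For a site center $p$, \eqref{e.kappa} says that $u$ is even or odd about $p$. So $u(p+1)\equiv u(p-1)$ or $u(p)\equiv0$. The description above excludes the first identity, and it allows the second only for $p=0$, $t=0$. This is case (1).

For a bond or flip center, \eqref{e.kappa} extends to all $j\ge p+1$. Comparing the difference equations at $p$ and $p+1$ shows that \eqref{e.kappa} is equivalent to
$$
u(p+1)=\kappa u(p),\qquad\kappa-\kappa^{-1}=V_{p+1}-V_p .
$$
So $u(p+1)/u(p)$ is a nonzero constant. By the degrees, $p=0$ and $\kappa=1/t$. This is case (2).

Conversely, in cases (1) and (2) the same computation shows that \eqref{e.kappa} holds for all $z$. An eigenvalue outside $\Sigma$ would then be a common pole of $m_+$ and $m_-$, contradicting Lemma~\ref{l.gap}. So $\mu$ is carried by $\Sigma_+$, and it is singular continuous by Lemma~\ref{l.point}(a).
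\end{proof}

Apart from the six exceptions, then, no state escapes from the boundary. For every $\psi\in\ell^2(\N)$, expansion in the eigenbasis gives
$$
\lim_{L\to\infty}\ \sup_{s\in\R}\ \sum_{j>L}\big|(e^{-isH_{\omega,t}}\psi)(j)\big|^2=0 .
$$
On the whole line, by contrast, the spectrum is continuous \cite{DKL}, so every state leaves every finite set in time average.

\appendix

\section{Background on Canonical Systems and Sturmian Words}\label{a}

\subsection{Canonical Systems}

The facts in this subsection can be found in \cite{dB,Rem}.

Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. A \emph{Hamiltonian} is a locally integrable function $H(t)\ge0$ with values in the real symmetric $2\times2$ matrices. Its fundamental matrix solves
$$
\partial_t\Phi=-z\Phi HJ,\qquad\Phi(0,z)=\one .
$$
Its \emph{curve} is $\Gamma(t)=\int_0^tH$. Curves that differ by a reparametrization are identified.

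A \emph{block} is a function $X(z)=\Phi(t_0,z)g$ with $t_0<\infty$ and $g\in\SL$. Constants are allowed. Products of blocks are blocks, and their curves are obtained by concatenation, using (C2).

\medskip\noindent(C1) \emph{De Branges' theorem} \cite[Chapter~5]{Rem}. If $\tr\Gamma(t)\to\infty$, then the Weyl function $m(z)=\lim_t\Phi(t,z)\cdot\tau$ exists on $\C_+$ and is independent of $\tau\in\C_+$. The map $\Gamma\mapsto m$ is a homeomorphism from the set of such curves, parametrized by their trace, onto the set of analytic maps from $\C_+$ to $\C_+\cup\R\cup\{\infty\}$. Both sets carry the topology of locally uniform convergence.

Nonreal constants correspond to rays with positive definite direction. The function $m(z)=z$ corresponds to a segment of rank one followed by a ray of rank one.

\medskip\noindent(C2) For $g\in\SL$ and $\eps>0$, the function $g\cdot m(\eps z)$ has the curve $\eps g\Gamma g^T$. For real $E$, the function $\Phi(t,E+z)\Phi(t,E)^{-1}$ is the fundamental matrix of the Hamiltonian $\Phi(t,E)H(t)\Phi(t,E)^T$. This defines the curve at energy $E$.

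The total increment of this curve over a block $X$ is the \emph{Gram matrix} $G_X(E)$. It satisfies
$$
G_{XY}(E)=G_X(E)+X(E)G_Y(E)X(E)^T .
$$
Its rank does not depend on $E$, and it vanishes exactly when $X$ is constant.

For a two-sided system, the curve of $m_-$ is $\Gamma_-(t)=\int_{-t}^0H$. The function $-m_-$ is the Weyl function of $\sigma\Gamma_-\sigma$. Thus, for real $S$ with $\det S=-1$, the identity $m_-=S\cdot m_+$ is equivalent to $\Gamma_-=S\Gamma_+S^T$.

\medskip\noindent(C3) For $z\in\C_+$, every block maps $\C_+$ into itself. A definite block maps $\C_+\cup\R\cup\{\infty\}$ onto a compact disk in $\C_+$, and so strictly contracts the hyperbolic metric.

\medskip\noindent(C4) Let $X_k$ be blocks for which $X_k(0)$ and $G_{X_k}(0)$ are bounded. Then, along a subsequence, they converge locally uniformly to a block, and their curves converge to its curve.

We also use the following elementary fact. A sequence of real matrices of determinant $\pm1$ is bounded if it maps some sequence in a compact subset of $\C\setminus\R$ to another such sequence.

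\subsection{Sturmian Words}

See \cite[Chapter~2]{Lo} and \cite{DL}. Let $\nu=[0;a_1,a_2,\ldots]$ have convergent denominators $q_n$, and let $\|\cdot\|$ denote the distance to $\Z$.

\medskip\noindent(S1) The subshift $\Omega_\nu$ is minimal and closed under reversal. The standard words are
$$
v_{-1}=1,\qquad v_0=0,\qquad v_1=v_0^{a_1-1}v_{-1},\qquad v_{n+1}=v_n^{a_{n+1}}v_{n-1}.
$$
For $n\ge2$, the word $v_{n-1}$ is a prefix of $v_n$, and $v_nv_{n-1}\ne v_{n-1}v_n$. Every factor of $\Omega_\nu$ occurs in $v_n$ for large $n$.

Every $\omega\in\Omega_\nu$ has a unique \emph{$n$-partition} into \emph{tiles} $v_n$ and $v_{n-1}$, in which consecutive tiles $v_{n-1}$ are separated by $a_{n+1}$ or $a_{n+1}+1$ tiles $v_n$. We call the tiles $v_{n-1}$ \emph{defects}. The $n$-partition refines the $(n+1)$-partition. The sequence of tiles is Sturmian, and defects have frequency $[0;a_{n+1}+1,a_{n+2},\ldots]$ in it.

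\medskip\noindent(S2) The factors of length $L$ correspond to the $L+1$ arcs cut out of the circle by $L+1$ consecutive multiples of $\nu$. If $L\ge q_N+q_{N-1}$, these arcs have length at most $\|q_{N-1}\nu\|$, by the three distance theorem.

Consider two words whose phases $\theta,\theta'\notin\Z+\nu\Z$ are at a small distance $\Delta$. They differ precisely on the pairs $\{j-1,j\}$ for which the short arc from $\theta+j\nu$ to $\theta'+j\nu$ contains $0$. If $\Delta<\|q_{N-1}\nu\|$, these values of $j$ are at least $q_N$ apart.

\medskip\noindent(S3) By Hecke's theorem \cite{He}, the number of occurrences of a factor of length $L$, starting in any given interval of sites, differs from its expected value by at most $L$.

Now let $\psi$ be a function on one-sided Sturmian words that varies by at most $C\rho^L$, with $\rho<1$, over words with a common prefix of length $L$. Write $\psi=\sum_L\psi_L$, where $\psi_L=O(\rho^L)$ depends on the first $L$ letters only. Since there are $L+1$ factors of length $L$, the sums of $\psi$ along $j$ consecutive shifts equal $j$ times the mean of $\psi$, up to a uniformly bounded error.

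\end{document}
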